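\documentclass[10pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}

\newcommand{\G}{\mathcal{G}}
\newcommand{\EX}{\mathcal{X}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}

\newtheorem{defin}{Definition}[section]
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{con}[thm]{Corollary}

\title{Nearly Optimal Mixing Time for All Gladiator Chains}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We bound the mixing time of the gladiator chain, the Markov chain on $S_n$ in which a random adjacent pair $u,v$ is chosen and $u$ is placed above $v$ with probability $s_u/(s_u+s_v)$. Haddadan and Winkler proved rapid mixing for three well-separated strengths. The recent solution of Fill's gap conjecture by Greaves and Zhu covers all strengths, but the mixing bound it yields depends on the strengths and is never better than order $n^4\log n$.

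We prove that every gladiator chain mixes in $\Oh(n^3\log^8 n)$ steps, with an absolute constant and no assumption on the strengths. Equal strengths require order $n^3\log n$ steps, so the exponent $3$ is optimal. The proof is a recursion that separates the odd positions from the even ones.
\end{abstract}

\section{Introduction}

An \emph{adjacent transposition chain} moves on the set $S_n$ of permutations by choosing two neighboring items $i,j$ at random and placing $i$ ahead of $j$ with a prescribed probability $p_{i,j}$. Such chains model card shuffling, ranking by pairwise comparison, and self-organizing lists. For a chain $\mathcal M$, let $t_\epsilon(\mathcal M)$ be the first time at which the total variation distance to stationarity is at most $\epsilon$ from every starting state, and let $t(\mathcal M)=t_{1/4}(\mathcal M)$.

The chain is \emph{monotone} if, for $i<j$, the number $p_{i,j}$ is at least $1/2$, nondecreasing in $j$ and nonincreasing in $i$. Fill \cite{Fill} conjectured that the unbiased chain has the smallest spectral gap among monotone chains. His motivating example was the \emph{gladiator chain}, where $p_{i,j}=s_i/(s_i+s_j)$ for positive strengths $s_i$. It shares its stationary distribution with the move-ahead-one rule for self-organizing lists; see \cite{Coester,Mizgerd} for recent work on that rule. The known results fall into four groups.

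\smallskip
\textbf{1. No bias.} When every $p_{i,j}$ is $1/2$, Wilson \cite{Wilson} showed that the mixing time is $\Theta(n^3\log n)$, and Lacoin \cite{Lacoin} proved cutoff.

\smallskip
\textbf{2. Bias bounded below.} Benjamini, Berger, Hoffman and Mossel \cite{BBHM} obtained $\Theta(n^2)$ for constant bias. Gheissari, Lee and Vigoda \cite{GLV} extended this to all chains with $p_{i,j}/p_{j,i}\ge1+\varepsilon$ for $i<j$, where $\varepsilon>0$ is fixed. This hypothesis excludes gladiators of nearly equal strength.

\smallskip
\textbf{3. Trees and teams.} Bhakta, Miracle, Randall and Streib \cite{BMRS} treated two structured families of biases. Haddadan and Winkler \cite{HW} considered gladiators in three teams whose strengths differ by factors larger than $2$. They proved a bound of $\Oh(n^{10})$ when teammates are indistinguishable, and $\Oh(n^{18})$ for the gladiator chain itself. Miracle and Streib \cite{MS} and Miracle, Streib and Streib \cite{MSS} allowed more teams, again with the bias between teams bounded below.

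\smallskip
\textbf{4. The spectral gap.} Greaves and Zhu \cite{GZ} proved Fill's conjecture; see also \cite{JM} for the equality cases. By the standard conversion, every monotone chain therefore mixes in $\Oh(n^3\log(1/\pi_{\min}))$ steps, where $\pi_{\min}$ is the smallest stationary probability. As $\pi_{\min}\le1/n!$, this bound is at best of order $n^4\log n$. It is of order $n^5$ for three teams of equal size with fixed distinct strengths, and of order $n^6$ for $s_i=2^i$.

\medskip
\textbf{Our Contribution.} We prove that every gladiator chain mixes in $\Oh(n^3\log^8n)$ steps (Theorem~\ref{main}). This removes both hypotheses of the main theorem of \cite{HW}, on the number of teams and on the ratios of strengths. It also improves the bound obtained from \cite{GZ} by a factor of at least $n^{1-o(1)}$ for every choice of strengths. In addition, we show that telling teammates apart costs an additive $\Oh(n^3\log n)$ steps (Theorem~\ref{reduction}), where the reduction in \cite{HW} costs a factor $\Oh(n^8)$.

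The main idea is a self-similarity. Once we know which gladiators stand in odd positions, the stationary distribution splits into two gladiator distributions of half the size, with squared strengths. Halving the size gains a factor $4$ in the time scale, and we prove that swaps at distance two lose at most a factor $4$. A riffling argument controls the entropy carried by the set of gladiators in odd positions.

Several ingredients are borrowed. We use the theorem of \cite{GZ}, and we refine its projection argument to obtain decay of correlations. The plan of a burn-in followed by spatial mixing is that of \cite{GLV}. Recursive proofs of log-Sobolev inequalities on $S_n$ go back to Lee and Yau \cite{LY}. Other debts are noted where they occur.

\smallskip
\textbf{Remark.} A factor $\log^7n$ remains between our bound and Wilson's lower bound. The self-similarity is special to gladiator chains, and we make no claim about other monotone chains.

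\smallskip
Section~\ref{defs} states the results and proves the reduction. Section~\ref{proof} proves the main theorem, using two inequalities about three gladiators that are verified in Section~\ref{three}.

\section{Definitions and Results}\label{defs}

We write $\sigma(k)$ for the gladiator in position $k$, and $x_u=\sigma^{-1}(u)$ for the position of gladiator $u$.

\begin{defin}\textbf{Gladiator chain.}
Each of $n\ge2$ gladiators has a strength $s_u=e^{\theta_u}$. A step of $\G(n)$ chooses $r\in[n-1]$ uniformly, and the gladiators $u,v$ in positions $r,r+1$ fight. Gladiator $u$ wins with probability $s_u/(s_u+s_v)$. The winner takes position $r+1$ and the loser takes position $r$.
\end{defin}

The chain is reversible with respect to
\begin{equation}\label{pi}
\pi(\sigma)=\frac1Z\exp\Big(\sum_u\theta_ux_u\Big).
\end{equation}

\begin{defin}\textbf{Linear particle system.}
A \emph{team} is a maximal set of gladiators of equal strength. The chain $\EX(n)$ is obtained from $\G(n)$ by recording only the team of the gladiator in each position.
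\end{defin}

\begin{thm}\label{main}
For all $n\ge2$ and all positive strengths,
\[
t(\EX(n))\le t(\G(n))\le\Oh(n^3\log^8n),
\]
where the implied constant is absolute.
\end{thm}

The first inequality holds because $\EX(n)$ is a projection of $\G(n)$. It has the following partial converse.

\begin{thm}\label{reduction}
For all positive strengths, $t(\G(n))\le t_{1/16}(\EX(n))+\Oh(n^3\log n)$.
\end{thm}

For well-separated teams, as in \cite{HW}, this removes the extra logarithms.

\begin{con}
Fix $\varepsilon>0$. If any two distinct strengths differ by a factor of at least $1+\varepsilon$, then $t(\G(n))\le\Oh_\varepsilon(n^3\log n)$, for any number of teams of any sizes.
\end{con}

\begin{proof}
Order each team arbitrarily and give fights between teammates odds $1+\varepsilon$ according to that order. This does not change $\EX(n)$. By \cite[Theorem 1.1]{GLV}, an adjacent transposition chain with $p_{i,j}/p_{j,i}\ge1+\varepsilon$ for all $i<j$ has $t_{1/16}=\Oh_\varepsilon(n^2)$. So does its projection $\EX(n)$. Now apply Theorem~\ref{reduction}.
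\end{proof}

\textbf{Notation.} Unless indicated otherwise, expectations, inner products and norms are those of $L^2(\pi)$. Let $E_{k,l}$ be conditional expectation given the gladiators in all positions other than $k,l$, and let $F_{k,l}=I-E_{k,l}$. Both are orthogonal projections. Put
\[
E_r=E_{r,r+1},\qquad F_r=F_{r,r+1},\qquad \F=\sum_rF_r,\qquad D(h)=\langle h,\F h\rangle=\sum_r\|F_rh\|^2 .
\]
The transition matrix of $\G(n)$ is $P=\frac1{n-1}\sum_rE_r=I-\frac1{n-1}\F$, which is positive semidefinite. Since gladiator chains are monotone, the following result applies.

\begin{thm}[Greaves and Zhu {\cite[Corollary 1.2]{GZ}}]\label{gap}
For any $m\ge2$ gladiators, the smallest nonzero eigenvalue of $\F$ is at least $1-\cos(\pi/m)\ge2/m^2$. In particular $\Var(h)\le\frac12m^2D(h)$.
\end{thm}

\subsection{Telling Teammates Apart (Proof of Theorem \ref{reduction})}

Fix $t$. For teammates $u,v$, let $\rho_{uv}(\sigma)$ be the probability that they do not fight each other in $t$ steps started from $\sigma$, and let $g=\operatorname{sign}(x_u-x_v)$. From their first fight on, the law of the chain is symmetric in $u$ and $v$. Hence $P^tg=\rho_{uv}\,g$. As $\E g=0$, Theorem~\ref{gap} gives $\E\rho_{uv}\le\|P^tg\|\le e^{-2t/n^3}$.

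Two copies of the chain that differ by exchanging $u$ and $v$ can be coupled to meet at the first fight of $u$ and $v$. Let $\rho$ be the sum of $\rho_{uv}$ over all pairs of teammates. It is invariant under relabelings within teams, and each such relabeling is a product of at most $n$ exchanges. So if $\sigma'$ is such a relabeling of $\sigma$, then
\[
\|P^t(\sigma,\cdot)-P^t(\sigma',\cdot)\|_{TV}\le\min\{1,n\rho(\sigma)\}.
\]
Let $\nu$ be the law of $\G(n)$ at time $t_{1/16}(\EX(n))$, and let $\bar\nu$ be its average over these relabelings. Then $\|\bar\nu-\pi\|_{TV}\le1/16$, so
\[
\|\nu P^t-\pi\|_{TV}\le\tfrac1{16}+\E_{\bar\nu}\min\{1,n\rho\}\le\tfrac18+n^3e^{-2t/n^3}.
\]
This is at most $1/4$ for some $t=\Oh(n^3\log n)$. \qed

\section{Arbitrary Strengths (Proof of the Main Theorem)}\label{proof}

\textbf{Notation.} Let $L=\lceil C_0\log n\rceil$, where $C_0\ge10$ is a sufficiently large absolute constant. The constants in $\Oh(\cdot)$ and the constants $c>0$ are absolute and do not depend on $C_0$. A quantity is \emph{negligible}, written $\eta$, if its absolute value is at most $n^{\Oh(1)}e^{-cL}$. The value of $\eta$ may change from line to line. It absorbs polynomial factors in $n$ and $L$, and it is as small as we wish once $C_0$ is large.

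An \emph{instance} consists of $m\le n$ gladiators with arbitrary log-strengths $\theta_u$. The symbols $\pi,F_r,D$ refer to the instance under discussion, but $L$ never changes. We write $\vartheta_1\le\dots\le\vartheta_m$ for the sorted log-strengths. The \emph{rank} of a gladiator is its index in this list, with ties broken arbitrarily.

\begin{defin}
A permutation $\sigma$ is \emph{tame} if $(l-k)(\theta_{\sigma(k)}-\theta_{\sigma(l)})\le L$ for all $k<l$.
\end{defin}

Exchanging a pair that violates this condition multiplies $\pi$ by more than $e^L$. Hence
\begin{equation}\label{wild}
\pi(\text{not tame})\le m^2e^{-L}.
\end{equation}
If $\sigma$ is tame and $d\ge1$, then
\begin{equation}\label{env}
\vartheta_{k-d}-L/d\ \le\ \theta_{\sigma(k)}\ \le\ \vartheta_{k+d}+L/d,
\end{equation}
each inequality holding whenever its index lies in $[m]$. Indeed, the $m-k-d+1$ gladiators in positions $\ge k+d$ all have log-strength at least $\theta_{\sigma(k)}-L/d$. This gives the upper bound, and the lower bound is symmetric.

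For $f\ge0$ let $\Ent f=\E[f\log f]-\E f\log\E f$. Theorem~\ref{main} follows from the next two statements.

\begin{lemma}\label{burn}
Suppose $\vartheta_n-\vartheta_1\le nL$. There is $t_0=\Oh(n^3L^2)$ such that, from any start and at any time $t\ge t_0$, the state of $\G(n)$ is tame with probability at least $1-\eta$.
\end{lemma}

\begin{thm}\label{lsi}
Suppose $\vartheta_n-\vartheta_1\le nL$. If $h\ge0$ is supported on tame permutations, then
\[
\Ent(h^2)\le\Oh(n^2L^7)\,D(h)+\eta\|h\|^2 .
\]
\end{thm}

\begin{proof}[Proof of Theorem~\ref{main}]
Assume first that $\vartheta_n-\vartheta_1\le nL$, so that $\log(1/\pi_{\min})\le2n^3L$. Let $f_t$ be the density of the chain at time $t$ with respect to $\pi$. For $t\ge t_0$, write $\sqrt{f_t}=h+h'$, where $h$ is the restriction of $\sqrt{f_t}$ to tame permutations. By Lemma~\ref{burn}, $\|h'\|^2$ is negligible. So are $D(h')\le n\|h'\|^2$ and $\Ent(h'^2)\le\|h'\|^2\log(1/\pi_{\min})$. The functional $\Ent$ is convex and homogeneous, hence subadditive. Theorem~\ref{lsi} therefore gives
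\[
\Ent f_t\le\Ent(h^2)+\Ent(h'^2)\le\Oh(n^2L^7)\,D(\sqrt{f_t})+\eta .
\]
The standard inequality $\Ent f\ge\Var\sqrt f$, applied conditionally, gives $\Ent f-\Ent(E_rf)\ge\|F_r\sqrt f\|^2$. Since $f_{t+1}=Pf_t$, convexity yields
\[
\Ent f_{t+1}\le\Ent f_t-D(\sqrt{f_t})/n .
\]
Thus the excess of $\Ent f_t$ over $\eta$ contracts by a factor $1-c/(n^3L^7)$ at each step. At some time $t=\Oh(n^3L^8)$ the entropy is negligible. By Pinsker's inequality, so is the distance to stationarity.

For general strengths we use a truncation; a similar device appears in \cite{Mizgerd}. Shrink every gap $\vartheta_{k+1}-\vartheta_k$ that exceeds $L$ to $L$. A winning probability changes only when the two log-strengths differ by at least $L$ both before and after, so it changes by at most $e^{-L}$. The original and truncated chains can thus be coupled for $t$ steps with failure probability at most $te^{-L}$. It follows that the time-$t$ laws of the original chain from any two starting states are negligibly far apart. For large $C_0$ their distance is at most $1/4$, and so $t(\G(n))\le t$.
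\end{proof}

We prove Lemma~\ref{burn} first. We then prove Theorem~\ref{lsi} when the line consists of a few cells on which the strengths vary little, and finally reduce the general case to that one.

\subsection{Reaching a Tame Permutation}

The next proof combines Wilson's heat equation \cite{Wilson} with exponential weights in the spirit of \cite{GPR}.

\begin{proof}[Proof of Lemma~\ref{burn}]
Let
\[
M(\sigma)=\max_v\sum_{u:\,x_u<x_v}(\theta_u-\theta_v)_+,\qquad
M'(\sigma)=\max_u\sum_{v:\,x_v>x_u}(\theta_u-\theta_v)_+ .
\]
Summing $\theta_{\sigma(k)}-\theta_{\sigma(l)}=(\theta_{\sigma(k)}-\theta_{\sigma(j)})+(\theta_{\sigma(j)}-\theta_{\sigma(l)})$ over $k\le j<l$ shows that $\sigma$ is tame if $M,M'\le L/2$. Reversing the line and negating $\theta$ exchanges $M$ and $M'$, so we treat only $M$.

We claim that if $R\ge L/2$ and $M\le2R$, then $n^3L$ steps later $M\le R$ with probability at least $1-\eta$. Since $M\le n^2L$ always, applying the claim to the last $\Oh(\log n)$ stretches of $n^3L$ steps before time $t$ proves the lemma.

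Put $\lambda=L/(4R)\le1/2$. For a real number $z$ and $0\le k\le n$, define
\[
a_u=e^{\lambda(\theta_u-z)_+},\qquad B_k=\#\{j>k:\theta_{\sigma(j)}\le z\},\qquad W_k=B_k\prod_{j\le k}a_{\sigma(j)} .
\]
Only a fight in positions $k,k+1$ can change $W_k$. We check that
\begin{equation}\label{sub}
E_kW_k\le\tfrac12(W_{k-1}+W_{k+1}).
\end{equation}
If both fighters have $\theta\le z$, this is an equality. If both have $\theta>z$, then the weaker one takes position $k$ with probability at least $1/2$, and \eqref{sub} follows from $a+a'\le1+aa'$ for $a,a'\ge1$. In the remaining case exactly one fighter has $\theta=z+\delta>z$. It has weight $a\le e^{\delta/2}$ and takes position $k$ with probability $p\le1/(1+e^\delta)\le1/(2a)$. With $B=B_{k+1}$, inequality \eqref{sub} reads
\[
(1-p)B+pa(B+1)\le\tfrac12(B+1+aB),
\]
which holds because $p\le1/2$, $a\ge1$ and $pa\le1/2$.

Initially $W_k\le ne^{2\lambda R}=ne^{L/2}$, and at all times $W_0,W_n\le n$. Let $w_k(t)$ be the expected value of $W_k-n$ after $t$ steps, for $0<k<n$. By \eqref{sub}, $w(t+1)\le Kw(t)$ entrywise, where $K$ is tridiagonal with diagonal entries $1-\frac1{n-1}$ and off-diagonal entries $\frac1{2(n-1)}$. This matrix is nonnegative, and its norm is $1-\frac{1-\cos(\pi/n)}{n-1}\le1-2/n^3$. So after $n^3L$ steps each $W_k$ has expectation at most $2n^2$.

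If $M>R$ at that time, and the maximum is attained at $v$, then $W_{x_v-1}\ge e^{L/4}$ for $z=\theta_v$. By Markov's inequality and a union bound over $v$ and $k$, this has probability at most $2n^4e^{-L/4}$.
\end{proof}

\subsection{Odd and Even Positions}

\textbf{Notation.} Let $\mu=h^2\pi$ be a probability measure, with $h\ge0$, and let $X$ be a function of the permutation. Write $H(\mu)=\Ent(h^2)$, and let $H_X(\mu)$ be the relative entropy of the law of $X$ under $\mu$ with respect to its law under $\pi$. The chain rule states that
\[
H(\mu)=H_X(\mu)+H(\mu\mid X),\qquad\text{where } H(\mu\mid X)=\E\big[\Ent_{\pi(\cdot\mid X)}(h^2)\big].
\]

We use the following \emph{splitting} property repeatedly. Partition the positions into intervals, or into odd and even positions, and let $X$ record the set of gladiators in each part. By \eqref{pi}, $\pi(\cdot\mid X)$ is a product of instances, one for each part. The log-strengths are unchanged for intervals and doubled for parity classes. In both cases a tame permutation restricts to tame permutations of the factors. By tensorization of entropy, $H(\mu\mid X)$ is at most the sum over the parts of the expected entropy in that part, with the other parts frozen.

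For parity classes, the moves of the factors are swaps at distance two. They are controlled by the next lemma, which is proved in Section~\ref{three}. The exact constant matters: any larger one would increase the exponent in Theorem~\ref{main}.

\begin{lemma}\label{series}
In every instance, $\|F_{k,k+2}h\|^2\le2\|F_kh\|^2+2\|F_{k+1}h\|^2$. Consequently $\sum_k\|F_{k,k+2}h\|^2\le4D(h)$.
\end{lemma}

\begin{defin}
Fix a partition of the positions into intervals, called \emph{cells}. For a cell $C$, let $\osc_C=\max_{k,l\in C}(\theta_{\sigma(k)}-\theta_{\sigma(l)})$. The permutation $\sigma$ is \emph{flat} if it is tame and $(|C|-1)\osc_C\le3L$ for every cell.
\end{defin}

Flatness implies $|C|\osc_C\le6L$. It is preserved when the partition is refined. It is also inherited by the factors of a splitting, with the induced cells: if a cell $C$ contains $\ell$ positions of one parity, then $2(\ell-1)\le|C|-1$.

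\begin{lemma}\label{parity}
Consider an instance of size $m$ with at most $q$ cells, and let $\mu=h^2\pi$ be a probability measure supported on flat permutations. Let $X$ record the set of gladiators in each cell, and let $J$ be the set of gladiators in odd positions. Then
\[
H_J(\mu)\le H(\mu\mid X)+\Oh\big(q^2L^2+m^2D(h)\big).
\]
\end{lemma}

\begin{proof}
We have $H_J(\mu)=\E_\mu\log\mu(J)-\E_\mu\log\pi(J)$. Step 1 bounds the first term, and Steps 2 and 3 bound the second. Name the gladiators by their ranks, so that $\theta_u=\vartheta_u$.

\smallskip
\emph{Step 1: $J$ is spread out.} Fix a value of $X$ that occurs under $\mu$, and a cell $C$ with $\ell$ positions, $r$ of them odd. Let $\pi_C$ be the corresponding factor of $\pi(\cdot\mid X)$. Fix a set $J_0$ of $r$ of its gladiators, and let $\Omega_0$ be the set of arrangements of the cell with $J_0$ in the odd positions. For $\tau\in\Omega_0$ and an $r$-subset $T\subseteq C$, form $\tau_T$ by moving $J_0$ to $T$ and the other gladiators to $C\setminus T$, keeping the order within each group. The map $(\tau,T)\mapsto\tau_T$ is a bijection onto all arrangements of the cell.

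Number the positions of $C$ from $1$ to $\ell$ and choose $T$ uniformly. The $j$th member of $J_0$ has position $2j-1$ or $2j$ in $\tau$, and mean position $j(\ell+1)/(r+1)$ in $\tau_T$. These differ by at most $3$, since $|\ell-2r|\le1$. The same holds for the other group. The displacements sum to zero, so
\[
\E_T\log\frac{\pi_C(\tau_T)}{\pi_C(\tau)}\ge-3\ell\osc_C\ge-18L .
\]
By Jensen's inequality, $1\ge\pi_C(\Omega_0)\binom\ell re^{-18L}$. Also $\binom\ell r\ge2^\ell/(\ell+1)\ge2^\ell e^{-L}$. Multiplying over the cells gives $\pi(J\mid X)\le2^{-m}e^{19qL}$. Conditioning reduces Shannon entropy, and projecting reduces relative entropy, so
\begin{equation}\label{step1}
\E_\mu\log\mu(J)\le\E_\mu\log\mu(J\mid X)\le H(\mu\mid X)-m\log2+19qL .
\end{equation}

\emph{Step 2: a lower bound on $\pi(J)$.} Fix a set $J$ of size $\lceil m/2\rceil$. Put $\xi_u=1$ for $u\in J$ and $\xi_u=-1$ otherwise. For any permutation $\tau$, form $\tau^J$ by moving $J$ to the odd positions and its complement to the even positions, keeping the order within each group. The number of members of $u$'s group that precede $u$ in $\tau$ is $\sum_{v:\,x_v<x_u}(1+\xi_u\xi_v)/2$. So $u$ is displaced by
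\[
\one\{u\notin J\}+\xi_u\sum_{v:\,x_v<x_u}\xi_v .
\]
Let $\zeta_k=\xi_1+\dots+\xi_k$ and $\phi(\zeta)=\zeta(\zeta-1)/2$. When $\tau$ is the identity, the displacement of $u$ equals $\phi(\zeta_u)-\phi(\zeta_{u-1})$. Note that $\phi(\zeta_0)=\phi(\zeta_m)=0$. Put $\gamma_k=\vartheta_{k+1}-\vartheta_k$. Summing by parts, and then correcting for each inversion of $\tau$, we obtain
\[
\log\frac{\pi(\tau)}{\pi(\tau^J)}=\sum_{k<m}\gamma_k\phi(\zeta_k)+\sum_{u<v}(\theta_v-\theta_u)\,\xi_u\xi_v\one\{x_v<x_u\}.
\]
The mean of this expression over $\tau\sim\pi$ is
\[
V(J)=\sum_{k<m}\gamma_k\phi(\zeta_k)+\sum_{u<v}c_{uv}\xi_u\xi_v,\qquad c_{uv}=c_{vu}=(\theta_v-\theta_u)\,\pi(x_v<x_u)\quad(u<v).
\]
The map $\tau\mapsto\tau^J$ is at most $2^m$-to-one. Jensen's inequality therefore gives
\begin{equation}\label{step2}
2^m\pi(J)\ge\sum_\tau\pi(\tau^J)\ge e^{-V(J)} .
\end{equation}
Given that $u<v$ occupy two specified positions at distance $d$, they are inverted with probability $1/(1+e^{d(\theta_v-\theta_u)})$. Hence $0\le c_{uv}\le\E|x_u-x_v|^{-1}$, and for every $u$,
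\begin{equation}\label{rows}
\sum_{v\ne u}c_{uv}\le2(1+\log m)=\Oh(L).
\end{equation}

\emph{Step 3: the mean of $V$.} By \eqref{step1} and \eqref{step2}, it remains to show that $\E_\mu V(J)=\Oh(\Delta^2+m^2D(h))$, where $\Delta=qL$.

Let $\sigma$ be flat and let $k$ lie in the cell $C$. Applying tameness to the first position of $C$ shows that $\theta_{\sigma(l)}\ge\theta_{\sigma(k)}-\osc_C-L/|C|$ for all $l\ge k$. So $\vartheta_k$ obeys the same lower bound. Together with the symmetric bound, this gives $|\theta_{\sigma(k)}-\vartheta_k|\le\osc_C+L/|C|$.

Call $u$ a \emph{$k$-crosser} if exactly one of $u$ and $x_u$ is at most $k$, and let $N_k$ be the number of $k$-crossers. Then
\begin{equation}\label{cross}
\sum_{k<m}\gamma_kN_k=\sum_k|\theta_{\sigma(k)}-\vartheta_k|=\Oh(\Delta).
\end{equation}
This remains true after any rearrangement of $\sigma$ within cells, which adds at most $6L$ per cell. For $J=J(\sigma)$, set
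\[
\beta_k=\zeta_k-\one\{k\text{ odd}\}=\sum_u\xi_u\big(\one\{u\le k\}-\one\{x_u\le k\}\big).
\]
Then $|\beta_k|\le N_k\le m$ and $0\le\phi(\zeta_k)\le\beta_k^2$. By \eqref{rows} and \eqref{cross},
\begin{equation}\label{sup}
|V|=\Oh(m\Delta)\quad\text{on flat permutations and their rearrangements within cells.}
\end{equation}

Divide each cell into pairs of adjacent positions, leaving at most one position unpaired. Starting from a fixed flat $\sigma$, let all these pairs fight once, independently. Write $\E'$ for expectation over these fights, and let $b_u=\E'\xi_u$. A gladiator $u$ paired with $u'$ in a cell $C$ has $|b_u|=\tanh(|\theta_u-\theta_{u'}|/2)\le\osc_C$. Hence $\sum_u|b_u|=\Oh(\Delta)$. Partners have $\xi_u\xi_v=-1$, and any other two signs are independent. So \eqref{rows} gives
\[
\E'\sum_{u<v}c_{uv}\xi_u\xi_v\le\sum_{u<v}c_{uv}|b_u||b_v|=\Oh(L\Delta).
\]
The pairs contribute independently to $\beta_k$. The contribution of a pair is bounded in absolute value by its number of $k$-crossers, which is at most $2$. So the variance of $\beta_k$ is at most $2\E'N_k$. Its mean is bounded in absolute value both by $\E'N_k$ and by $1+\sum_u|b_u|$. Hence $\E'\beta_k^2=\Oh(\Delta)\,\E'N_k$, and \eqref{cross} gives $\E'V\le\Oh(\Delta^2)$.

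Finally, let $\bar E$ be the product of the commuting projections $E_r$ that correspond to the pairs. If $\sigma\sim\mu$, then the permutation after the fights has density $\bar E(h^2)$. Put $\bar h=\bar Eh$, so that $\|h-\bar h\|^2\le D(h)$. Since $\bar E$ fixes $\bar h^2$ and contracts $L^1(\pi)$,
\[
\|h^2-\bar E(h^2)\|_1\le2\|h^2-\bar h^2\|_1\le4\sqrt{D(h)} .
\]
With \eqref{sup}, this gives $\E_\mu V\le\Oh\big(\Delta^2+m\Delta\sqrt{D(h)}\big)\le\Oh(\Delta^2+m^2D(h))$.
\end{proof}

\begin{prop}\label{few}
Let $q\ge L$. In an instance of size $m\le n$ with at most $q$ cells, every $h\ge0$ supported on flat permutations satisfies
\[
\Ent(h^2)\le\Oh(q^2L^3)\,(m-1)^2D(h).
\]
\end{prop}

\begin{proof}
Let $\Lambda_j$ be the least constant such that $\Ent(h^2)\le\Lambda_j(m-1)^2D(h)$ in all such situations with $m\le2^j$. Thus $\Lambda_0=0$. Let $2\le m\le2^j$ and let $\mu=h^2\pi$ be a probability measure.

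Each parity class has a size $m'\le2^{j-1}$ with $m'-1\le(m-1)/2$. Splitting and Lemma~\ref{series} give
\[
H(\mu\mid J)\le\Lambda_{j-1}\frac{(m-1)^2}4\sum_k\|F_{k,k+2}h\|^2\le\Lambda_{j-1}(m-1)^2D(h).
\]
Next, refine the partition into at most $q+L\le2q$ cells, each of size at most $\lceil m/L\rceil$. This size is at most $2^{j-1}$ and at most $1+(m-1)/L$. Let $X$ record the sets in the refined cells. Splitting gives
\[
H(\mu\mid X)\le L^{-2}\Lambda_{j-1}(m-1)^2D(h).
\]
Apply Lemma~\ref{parity} to the refined partition. By the chain rule and homogeneity, every $g\ge0$ supported on flat permutations satisfies
\begin{equation}\label{defect}
\Ent(g^2)\le\big[(1+L^{-2})\Lambda_{j-1}+\Oh(1)\big](m-1)^2D(g)+\Oh(q^2L^2)\|g\|^2 .
\end{equation}

We remove the last term by a variant of Rothaus's tightening argument \cite{Rothaus} that respects supports. Let $\|h\|=1$ and $g=(h-1)_+$. Then $g$ is supported on flat permutations, $D(g)\le D(h)$ and $\|g\|\le1$. By Theorem~\ref{gap},
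\[
\|g\|^2\le\|h-1\|^2=2(1-\E h)\le2\Var(h)\le m^2D(h).
\]
For all $x\ge0$ we have
\[
x^2\log x^2-x^2+1\le(x-1)_+^2\log_+\big((x-1)_+^2\big)+\Oh\big((x-1)^2\big).
\]
Indeed, the left side vanishes to second order at $x=1$, and for large $x$ the two logarithmic terms differ by $\Oh(x\log x)$. Also, if $g\neq0$, then $\E[g^2\log_+g^2]\le\E[g^2\log_+(g^2/\|g\|^2)]\le\Ent(g^2)+\|g\|^2$. Therefore $\Ent(h^2)\le\Ent(g^2)+\Oh(m^2)D(h)$. Applying \eqref{defect} to $g$ gives
\[
\Lambda_j\le(1+L^{-2})\Lambda_{j-1}+\Oh(q^2L^2).
\]
We need only $j\le\lceil\log_2n\rceil\le L$, and in this range $\Lambda_j=\Oh(q^2L^3)$.
\end{proof}

\subsection{Barriers and Decay of Correlations}

An instance may need many cells to make its tame permutations flat. We show that this happens only when the line contains many barriers, and that barriers make distant parts of the line nearly independent.

\begin{defin}
A \emph{barrier} is an integer interval $[a,a+5d]\subseteq[m]$, with $d$ a positive integer, such that $d(\vartheta_{a+3d}-\vartheta_{a+2d})\ge3L$. Its \emph{level} is $(\vartheta_{a+2d}+\vartheta_{a+3d})/2$.
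\end{defin}

By \eqref{env}, every tame $\sigma$ satisfies
\begin{equation}\label{sep}
\theta_{\sigma(k)}<\text{level}\ \text{ for }k\le a+d,\qquad\theta_{\sigma(k)}>\text{level}\ \text{ for }k\ge a+4d .
\end{equation}

\begin{lemma}\label{cells}
If an interval $I$ contains at most $K$ pairwise disjoint barriers, then it can be partitioned into $\Oh((K+1)L)$ cells so that $(|C|-1)\osc_C\le3L$ for every cell $C$ and every tame $\sigma$.
\end{lemma}

\begin{proof}
Consider dyadic intervals $C=(b,b+\ell]$, where $\ell$ is a power of two dividing $b$. Let $C^*=[b-7\ell,b+8\ell]$, which has the form $[a,a+5d]$ with $d=3\ell$. Call $C$ \emph{safe} if $C^*\subseteq I$ and $C^*$ is not a barrier. In that case $\vartheta_{b+2\ell}-\vartheta_{b-\ell}<L/\ell$, so \eqref{env} with $d=\ell$ gives $\osc_C\le3L/\ell$.

Partition $I$ into the maximal dyadic subintervals that are safe or are singletons. The dyadic parent of each of these meets $I$ and is not safe. Among the dyadic intervals of a given length that meet $I$, only $\Oh(1)$ have $C^*\not\subseteq I$. At most $16K$ of the others are unsafe, because taking every sixteenth interval makes the sets $C^*$ disjoint. There are $\Oh(L)$ possible lengths.
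\end{proof}

For a function $h$, put
\[
y_r=\|F_rh\|^2,\qquad Q_r=\tfrac12(y_r+y_{r+1})+2\langle F_rh,F_{r+1}h\rangle .
\]
The angle bound used in \cite{GZ} gives $Q_r\ge0$. We need the following strengthening, also proved in Section~\ref{three}.

\begin{lemma}\label{strict}
Let $U$ be any set of gladiators, and let $z_r=\|\one\{\sigma(r),\sigma(r+1)\in U\}\,F_rh\|$. Then $Q_r\ge c\,(z_r-z_{r+1})^2$ for $1\le r\le m-2$.
\end{lemma}

\begin{lemma}\label{cov}
In any instance, if $L$ disjoint barriers lie between the ranks of $u$ and $v$, then $\Cov(x_u,x_v)$ is negligible.
\end{lemma}

\begin{proof}
Let $u$ have the smaller rank. Let $b$ be the right end of the first barrier and $b'$ the left end of the last. By \eqref{sep}, the functions $g_1=\min\{x_u,b\}$ and $g_2=\max\{x_v,b'\}$ agree with $x_u$ and $x_v$ on tame permutations. By \eqref{wild}, it suffices to bound $\Cov(g_1,g_2)$.

Let $h=\int_0^\infty e^{-t\F}(g_2-\E g_2)\,dt$, so that $\F h=g_2-\E g_2$. The integrand is bounded by $n$, and by Theorem~\ref{gap} its $L^2$ norm is at most $ne^{-2t/n^2}$. Its $L^4$ norm is then at most $ne^{-t/n^2}$. Hence $\|h\|_4\le n^3$ and $y_r\le n^6$. By Cauchy--Schwarz and \eqref{wild}, permutations that are not tame contribute negligibly to each $y_r$.

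For $1\le r<b'$ we have $F_r\F h=F_rg_2=0$. If $|r-r'|\ge2$, then $F_r$ and $F_{r'}$ are commuting projections, so $\langle F_rh,F_{r'}h\rangle\ge0$. With the convention $F_0=0$, it follows that
\[
0=\langle F_rh,\F h\rangle\ge y_r+\langle F_{r-1}h,F_rh\rangle+\langle F_rh,F_{r+1}h\rangle .
\]
Equivalently,
\begin{equation}\label{convex}
y_{r-1}-2y_r+y_{r+1}\ge2(Q_{r-1}+Q_r)\qquad(1\le r<b').
\end{equation}
Every $Q_r$ is nonnegative, including $Q_0=y_1/2$. So $y$ is convex on $[0,b']$. It is also nondecreasing there, because $y_0=0$.

Let $[a,a+5d]$ be one of the $L-2$ middle barriers, and let $U$ be the set of gladiators below its level. By \eqref{sep}, $z_a^2\ge y_a-\eta$ and $z_{a+4d}^2\le\eta$. Sum \eqref{convex} over $a<r\le a+4d$, and apply Lemma~\ref{strict} and Cauchy--Schwarz:
\[
y_{a+4d+1}-y_{a+4d}\ge2\sum_{r=a}^{a+4d-1}Q_r\ge\frac c{2d}(z_a-z_{a+4d})^2\ge\frac c{2d}\Big(\frac{y_a}2-\eta\Big).
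\]
By convexity, each of the $d$ increments of $y$ from $a+4d$ to $a+5d$ is at least this large. Thus $y_{a+5d}\ge(1+c/4)y_a-\eta$. Iterating over the middle barriers gives $y_b\le(1+c/4)^{-(L-2)}n^6+\eta$, which is negligible. Finally, $F_rg_1=0$ for $r\ge b$, so
\[
|\Cov(g_1,g_2)|=|\langle g_1,\F h\rangle|\le\sum_{r<b}\|F_rg_1\|\sqrt{y_r}\le n^2\sqrt{y_b}.\qedhere
\]
\end{proof}

We can now finish. The passage from near-independence to factorization of entropy is a standard step for spin systems; see \cite{Cesi}.

\begin{proof}[Proof of Theorem~\ref{lsi}]
Name the gladiators by their ranks. Put $r_0=0$, and let $r_{j+1}$ be the least $r\le n$ such that $(r_j,r]$ contains $L+2$ disjoint barriers. Stop when there is no such $r$. The cuts $r_1<\dots<r_p$ divide $[n]$ into pieces, each containing at most $L+2$ disjoint barriers. Let $A_j$ be the set of gladiators in the first $r_j$ positions, and let $\mathcal A_j$ be the set of values that $A_j$ takes on tame permutations. For a set $A$ of gladiators, let $Z(A)$ be the normalizing factor of the instance they form.

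Fix $1\le j<p$ and $L+2$ disjoint barriers in $(r_j,r_{j+1}]$. Let $b$ be the right end of the first and $b'$ the left end of the last. By \eqref{sep}, any $A\in\mathcal A_j$ and $A'\in\mathcal A_{j+1}$ satisfy $A\subseteq[b]$ and $[b']\subseteq A'$. So $A'\setminus A$ consists of three groups:
\begin{enumerate}
\item the weak group $[b]\setminus A$, whose size does not depend on $A$;
\item the fixed middle group $(b,b')$, which contains $L$ disjoint barriers;
\item the strong group $A'\cap[b',n]$, whose size does not depend on $A'$.
\end{enumerate}
Fix reference sets $\tilde A\in\mathcal A_j$ and $\tilde A'\in\mathcal A_{j+1}$. Interpolate the log-strengths of the weak group linearly, with a parameter $\alpha\in[0,1]$, from those given by $\tilde A$ to those given by $A$. Do the same for the strong group with a parameter $\alpha'$. In every interpolated instance the three groups keep their order, so the $L$ barriers of the middle group lie between the other two groups. By \eqref{pi},
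\[
\partial_\alpha\partial_{\alpha'}\log Z=\sum_{u\text{ weak}}\ \sum_{v\text{ strong}}(\partial_\alpha\theta_u)(\partial_{\alpha'}\theta_v)\Cov(x_u,x_v).
\]
The derivatives of $\theta$ are at most $nL$ in absolute value, so this is negligible by Lemma~\ref{cov}. Integrating over the unit square gives
\begin{equation}\label{ratio}
\log Z(A'\setminus A)=\log Z(A'\setminus\tilde A)+\log Z(\tilde A'\setminus A)-\log Z(\tilde A'\setminus\tilde A)+\eta .
\end{equation}

Every tuple in $\mathcal A_1\times\dots\times\mathcal A_p$ is nested. With $A_0=\emptyset$ and $A_{p+1}=[n]$, its probability is
\[
\pi(A_1,\dots,A_p)=\frac1Z\prod_{j=0}^pZ(A_{j+1}\setminus A_j)\exp\Big(r_j\sum_{u\in A_{j+1}}\theta_u-r_j\sum_{u\in A_j}\theta_u\Big).
\]
By \eqref{ratio}, this is within a factor $e^{\pm\eta}$ of a product $\prod_j\varphi_j(A_j)$. By \eqref{wild}, these tuples have total probability at least $1-\eta$. We may therefore take each $\varphi_j$ to be a probability distribution on $\mathcal A_j$.

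Let $X=(A_j)_{j\text{ odd}}$ and $Y=(A_j)_{j\text{ even}}$, for $1\le j\le p$, and let $\varphi_X,\varphi_Y$ be the corresponding products of the $\varphi_j$. The laws of $X$ and $Y$ under $\pi$ are at least $e^{-\eta}\varphi_X$ and $e^{-\eta}\varphi_Y$. Normalize $h$ so that $\mu=h^2\pi$ is a probability measure. Relative entropy $\mathrm{KL}$ with respect to a product measure is superadditive, so
\[
H_X(\mu)+H_Y(\mu)\le\mathrm{KL}(\mu_X\|\varphi_X)+\mathrm{KL}(\mu_Y\|\varphi_Y)+\eta\le\mathrm{KL}(\mu_{X,Y}\|\varphi_X\otimes\varphi_Y)+\eta\le H(\mu)+\eta .
\]
By the chain rule, this says that
\[
H(\mu)\le H(\mu\mid X)+H(\mu\mid Y)+\eta .
\]
Conditioning on $X$, or on $Y$, splits the line into intervals made of at most two pieces. Each contains at most $2L+5$ disjoint barriers. By Lemma~\ref{cells}, each has a partition into $\Oh(L^2)$ cells for which the restriction of every tame permutation is flat. Splitting and Proposition~\ref{few}, with $q=\Oh(L^2)$, bound both conditional entropies by $\Oh(n^2L^7)D(h)$.
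\end{proof}

\section{Three Gladiators (Proofs of Lemmas \ref{series} and \ref{strict})}\label{three}

Both lemmas concern three consecutive positions. Condition on the gladiators in all other positions. We are left with three gladiators, of strengths $s_1,s_2,s_3$, and the arrangement $(i,j,k)$ has probability proportional to $s_k/s_i$. The inequalities are homogeneous, so we use these weights without normalizing. Below, $(i,j,k)$ is always a cyclic shift of $(1,2,3)$, and sums run over $k$. Define
\begin{align*}
\alpha_k&=h(i,j,k)-h(j,i,k),&P_k&=s_i/s_k+s_j/s_k,\\
\beta_k&=h(k,i,j)-h(k,j,i),&P'_k&=s_k/s_i+s_k/s_j,\\
\delta_k&=h(i,k,j)-h(j,k,i),&R_k&=s_i/s_j+s_j/s_i .
\end{align*}
Two states of weights $w,w'$ on which $h$ differs by $\alpha$ contribute $\alpha^2/(1/w+1/w')$ to the squared norm of the corresponding projection. Hence
\[
\|F_1h\|^2=\sum\alpha_k^2/P_k,\qquad\|F_2h\|^2=\sum\beta_k^2/P'_k,\qquad\|F_{1,3}h\|^2=\sum\delta_k^2/R_k .
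\]
Let $\Gamma=\sum_\sigma\operatorname{sign}(\sigma)h(\sigma)$. Direct substitution gives
\begin{equation}\label{lin}
\sum\alpha_k=\sum\beta_k=\Gamma,\qquad\delta_k=\alpha_k+\beta_k-\Gamma .
\end{equation}
Put $S=\sum s_k$, $S'=\sum1/s_k$ and $T=\sum R_k\ge6$. Then $P_k=S/s_k-1$ and $P'_k=S's_k-1$. Moreover,
\[
\sum P_k=\sum P'_k=T,\qquad SS'=T+3,\qquad P_k+P'_k=R_i+R_j,\qquad P_kP'_k=R_k+2 .
\]

For equal strengths, Lemma~\ref{series} is a three-vertex case of the octopus inequality of Caputo, Liggett and Richthammer \cite{CLR}. We show that its constant survives arbitrary strengths.

\begin{proof}[Proof of Lemma~\ref{series}]
Put $y_k=\delta_k/R_k$ and $z_k=y_k-\frac12(y_1+y_2+y_3)$, so that $y_k=-(z_i+z_j)$. Let $G=\sum(P_k-P'_k)z_k$ and $t=G/(2T)$. By \eqref{lin},
\[
\|F_{1,3}h\|^2=\sum y_k\delta_k=\sum(z_k-t)\alpha_k+\sum(z_k+t)\beta_k .
\]
By Cauchy--Schwarz, $\|F_{1,3}h\|^4\le N\,(\|F_1h\|^2+\|F_2h\|^2)$, where
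\[
N=\sum P_k(z_k-t)^2+\sum P'_k(z_k+t)^2=\sum(R_i+R_j)z_k^2-\frac{G^2}{2T}.
\]
So it suffices to show that $N\le2\|F_{1,3}h\|^2=2\sum R_k(z_i+z_j)^2$.

Put $p=\sum s_kz_k$ and $p'=\sum z_k/s_k$. Then $pp'=\sum z_k^2+\sum R_kz_iz_j$, and so
\begin{equation}\label{slack}
2\sum R_k(z_i+z_j)^2-N=\sum(R_i+R_j-4)z_k^2+4pp'+\frac{G^2}{2T}.
\end{equation}
Since $G=Sp'-S'p$, we have $4pp'\ge-G^2/(SS')=-G^2/(T+3)$.

Next, $G$ is the sum of the six terms $(s_l/s_k-s_k/s_l)z_k$ with $l\ne k$. We have $(x-1/x)^2=(R-2)(R+2)$ when $R=x+1/x$. So Cauchy--Schwarz gives
\[
G^2\le\sum(R_i+R_j+4)\cdot\sum(R_i+R_j-4)z_k^2=(2T+12)\sum(R_i+R_j-4)z_k^2 .
\]
Thus \eqref{slack} is at least $G^2\big(\frac1{2T+12}-\frac1{T+3}+\frac1{2T}\big)$. This is nonnegative by convexity of $1/x$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{strict}]
Put $\tilde a_k=\alpha_k/\sqrt{P_k}$ and $\tilde b_k=\beta_k/\sqrt{P'_k}$. Write $D=\sum(\tilde a_k^2+\tilde b_k^2)$ and $Q=D/2+2\langle F_1h,F_2h\rangle$. It suffices to prove that
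\begin{equation}\label{local}
\sum(\tilde a_k-\tilde b_k)^2=\Oh(Q).
\end{equation}
Indeed, in a general instance, $z_r^2$ is a weighted sum of the terms $\tilde a_k^2\one\{i,j\in U\}$ over $k$ and over the conditionings. Likewise $z_{r+1}^2$ is the sum of the terms $\tilde b_k^2\one\{i,j\in U\}$, and $Q_r$ is the sum of the quantities $Q$, with the same weights. The lemma then follows from \eqref{local} and the triangle inequality in $\ell^2$.

We begin with the eigenvalue computation of \cite{Fill,GZ}. The operator $E_1E_2E_1$ acts on functions of the last gladiator as a Markov kernel. It moves to $k$, from either other state, with probability $\omega_k=s_k^2/((s_k+s_i)(s_k+s_j))$. Its nontrivial eigenvalues therefore both equal
\[
\kappa^2:=1-\sum\omega_k=\frac2{T+2},\qquad\kappa>0 .
\]
On functions of mean zero, $\|E_2E_1\|=\kappa$, so $\|E_1+E_2\|\le1+\kappa$. The nonzero eigenvalues of $F_1+F_2$ are thus at least $1-\kappa$, and
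\[
Q=\|F_1h+F_2h\|^2-D/2\ge(1/2-\kappa)D .
\]
With $\tau=T-6\ge0$, this gives
\begin{equation}\label{mass}
\min\{\tau,1\}\,D=\Oh(Q).
\end{equation}
If $\tau\ge1$, then \eqref{local} follows at once.

Suppose $\tau<1$. Since $0\le R_k-2\le\tau$, we have $P_k,P'_k=2+\Oh(\sqrt\tau)$ and $P_kP'_k=4+\Oh(\tau)$. Put
\[
a_k=\alpha_k/P_k,\qquad b_k=\beta_k/P'_k,\qquad A=\sum a_k/s_k,\qquad B=\sum s_kb_k .
\]
The arrangement $\sigma$ that starts with $l$ and ends with $k$ has weight $w=s_k/s_l$. At this arrangement, $wF_1h=\operatorname{sign}(\sigma)a_k$ and $wF_2h=\operatorname{sign}(\sigma)b_l$. Therefore
\[
\langle F_1h,F_2h\rangle=\sum_{k\ne l}\frac{s_l}{s_k}a_kb_l=AB-\sum a_kb_k,
\]
and so
\[
2Q=\sum(\tilde a_k^2+\tilde b_k^2-4a_kb_k)+4AB\ge\sum(\tilde a_k-\tilde b_k)^2+4AB-\Oh(\tau)D .
\]
The first identity in \eqref{lin} says that $SA-S'B=\sum(a_k-b_k)$. Since $SS'\ge9$,
\[
4AB\ge-\frac{(SA-S'B)^2}{SS'}\ge-\frac13\sum(a_k-b_k)^2\ge-\frac13\sum(\tilde a_k-\tilde b_k)^2-\Oh(\tau)D .
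\]
The last step uses $a_k-b_k=(\tilde a_k-\tilde b_k)/\sqrt2+\Oh(\sqrt\tau)(|\tilde a_k|+|\tilde b_k|)$. Hence $\frac23\sum(\tilde a_k-\tilde b_k)^2\le2Q+\Oh(\tau)D$, and \eqref{mass} gives \eqref{local}.
\end{proof}

\begin{thebibliography}{99}\small

\bibitem{BBHM} I. Benjamini, N. Berger, C. Hoffman and E. Mossel. Mixing times of the biased card shuffling and the asymmetric exclusion process. \emph{Trans. Amer. Math. Soc.} 357 (2005).

\bibitem{BMRS} P. Bhakta, S. Miracle, D. Randall and A. P. Streib. Mixing times of Markov chains for self-organizing lists and biased permutations. \emph{SODA} 2013.

\bibitem{CLR} P. Caputo, T. M. Liggett and T. Richthammer. Proof of Aldous' spectral gap conjecture. \emph{J. Amer. Math. Soc.} 23 (2010).

\bibitem{Cesi} F. Cesi. Quasi-factorization of the entropy and logarithmic Sobolev inequalities for Gibbs random fields. \emph{Probab. Theory Related Fields} 120 (2001).

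\bibitem{Coester} C. Coester. Transposition is nearly optimal for IID list update. arXiv:2603.10244.

\bibitem{Fill} J. A. Fill. An interesting spectral gap problem. Manuscript, 2003.

\bibitem{GLV} R. Gheissari, H. Lee and E. Vigoda. Mixing of general biased adjacent transposition chains. arXiv:2511.02725.

\bibitem{GZ} G. Greaves and H. Zhu. Spectral gap of biased adjacent-transposition chains. arXiv:2603.26303.

\bibitem{GPR} S. Greenberg, A. Pascoe and D. Randall. Sampling biased lattice configurations using exponential metrics. \emph{SODA} 2009.

\bibitem{HW} S. Haddadan and P. Winkler. Mixing time for some adjacent transposition Markov chains. arXiv:1604.00870.

\bibitem{JM} V. Jain and C. Mizgerd. Equality in Fill's spectral gap problem. arXiv:2604.03937.

\bibitem{Lacoin} H. Lacoin. Mixing time and cutoff for the adjacent transposition shuffle and the simple exclusion. \emph{Ann. Probab.} 44 (2016).

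\bibitem{LY} T.-Y. Lee and H.-T. Yau. Logarithmic Sobolev inequality for some models of random walks. \emph{Ann. Probab.} 26 (1998).

\bibitem{MS} S. Miracle and A. P. Streib. Rapid mixing of $k$-class biased permutations. \emph{LATIN} 2018.

\bibitem{MSS} S. Miracle, A. P. Streib and N. Streib. Iterated decomposition of biased permutations via new bounds on the spectral gap of Markov chains. \emph{Theory of Computing} 21(3) (2025).

\bibitem{Mizgerd} C. Mizgerd. Transposition achieves OPT$+O(1)$ in polynomial time for IID list update. arXiv:2609.28397.

\bibitem{Rothaus} O. S. Rothaus. Analytic inequalities, isoperimetric inequalities and logarithmic Sobolev inequalities. \emph{J. Funct. Anal.} 64 (1985).

\bibitem{Wilson} D. B. Wilson. Mixing times of lozenge tiling and card shuffling Markov chains. \emph{Ann. Appl. Probab.} 14 (2004).

\end{thebibliography}

\end{document}
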